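\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Super-exponentially narrow resonances of Lipschitz obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the widths of scattering resonances for Dirichlet obstacles with Lipschitz boundary. For smooth obstacles, a theorem of Burq states that resonances approach the real axis at most exponentially fast. We prove that this fails for Lipschitz obstacles in every dimension $d\ge5$: for each $p$, there is one with infinitely many resonances $\lambda$ of width less than $\exp(-|\lambda|^p)$. The same construction gives a bounded Lipschitz domain in which the Lebeau--Robbiano spectral inequality fails and the heat equation is not null controllable from any interior set. The proof combines a domain decomposition for rough obstacles with quasimodes in thin grooves, which are produced by exponentially small displacements of a wall.
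\end{abstract}

\section{Introduction}

The imaginary part of a scattering resonance measures how quickly a trapped wave leaks to infinity. For smooth obstacles there is a universal limit on how slow this leakage can be. Burq \cite{Burq} proved that, whatever the geometry, resonances with large real part satisfy $|\im\lambda|\ge e^{-C\re\lambda}$, and that the cut-off resolvent at real frequency $k$ is $O(e^{Ck})$. These are the standard worst-case bounds in the numerical analysis of the Helmholtz equation, where obstacles are usually assumed only to be Lipschitz.

Closely related estimates govern the control of heat. In a smooth bounded domain, sums of Dirichlet eigenfunctions of frequency at most $k$ can be observed from any open subset at cost $e^{Ck}$, and the heat equation is null controllable \cite{LR,FI,JL}. Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ} extended both facts to Lipschitz domains that are \emph{locally star-shaped}, which include $C^1$ domains and convex domains. To our knowledge, it has remained open whether these results, or Burq's theorem, hold for all Lipschitz boundaries.

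In this article, we show that they do not. Our contributions, valid in every dimension $d\ge5$, are the following.
\begin{enumerate}
\item We construct Lipschitz obstacles with resonances of width less than $\exp(-|\lambda|^p)$, for any given $p$ (see Theorem \ref{th:main}).
\item We deduce that, even for smooth obstacles, the constants in Burq's theorem cannot be bounded in terms of the Lipschitz character.
\item We construct a bounded Lipschitz domain in which the heat equation is not null controllable from any interior set, in any time (see Theorem \ref{th:heat}).
\end{enumerate}
Dimensions $2$, $3$ and $4$ are not covered.

Our treatment of resonances is adapted from R\"osler and Stepanenko \cite{RS}. They cut the domain along a smooth interface, so that the rough boundary enters only through a Sobolev space. Resonances become the zeros of an analytic Fredholm family, and Gohberg--Sigal theory makes them stable under Mosco convergence. We use a quantitative form of this reduction, in the manner of \cite{TZ,Stef}, to turn quasimodes into resonances.

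The quasimodes are the new part of the paper. They pass through a sequence of modes with increasing rates of decay. This scheme goes back to the counterexamples to unique continuation of Pli\v s, Miller and Meshkov \cite{Plis,Miller,Meshkov}; see also \cite{KLP}. In those works the coefficients of the equation are adjusted. Here only the boundary may be moved, and we find its displacement by duality from an interpolation inequality, as in \cite{LR,Rob}.

The closest earlier negative result is due to Chandler-Wilde and Sadeghi \cite{CWS1}, who showed that the cut-off resolvent can grow arbitrarily fast for a compact obstacle made of infinitely many slit boxes. That obstacle is not Lipschitz. In the other direction, polynomial resolvent bounds hold outside a set of frequencies of small measure, for Lipschitz obstacles \cite{LSW} and for all compact ones \cite{CWS2}.

\section{Overview of results}

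In this section, we fix terminology, state the two theorems and describe the construction.

\subsection{Scattering resonances}

An \emph{obstacle} is a compact set $K\subset\R^d$ with connected complement $K^c$. A bounded open set is \emph{Lipschitz} if, near each boundary point and after a rotation, it is the region above the graph of a Lipschitz function. An obstacle is Lipschitz if it is the closure of such a set.

Let $R(k)=(-\Delta-k^2)^{-1}$, $\im k>0$, be the resolvent of the Dirichlet Laplacian on $K^c$. Let $\chi\in C_c^\infty(\R^d)$ equal $1$ on a ball containing $K$. Then $\chi R(k)\chi$ continues meromorphically to $\re k>0$, and its poles are the \emph{resonances} \cite[Chapter 4]{DZ}. Equivalently, $k$ is a resonance if $(\Delta+k^2)u=0$ has a non-zero outgoing solution on $K^c$ satisfying the Dirichlet condition. By Rellich's uniqueness theorem, every such $k$ has $\im k<0$.

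\subsection{Main resonance result}

\begin{theorem}\label{th:main}
Let $d\ge5$ and $p>1$. There exist a Lipschitz obstacle $K\subset\R^d$ and real numbers $k_j\to\infty$ such that the following holds.
\begin{enumerate}
\item[(a)] For each $j$, we have $\|\chi R(k_j)\chi\|_{L^2\to L^2}\ge\exp(k_j^p)$, and $K$ has a resonance $\lambda_j$ with
\[
|\lambda_j-k_j|<\exp(-k_j^p).
\]
\item[(b)] There are smooth obstacles $K_n\downarrow K$, with uniformly bounded Lipschitz character, such that for each $j$ and all large $n$, $K_n$ has a resonance within distance $\exp(-k_j^p)$ of $k_j$.
\end{enumerate}
\end{theorem}

In (b), the number of boundary charts, their size and their Lipschitz constants are independent of $n$. The Lipschitz constant of $K$ depends on $p$.

\subsection{Main controllability result}

Let $\Omega$ be a bounded domain and let $O\subset\Omega$ be measurable. The heat equation is \emph{null controllable} from $O$ in time $T$ if, for every $u_0\in L^2(\Omega)$, there is $F\in L^2((0,T)\times\Omega)$ such that the solution of
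\[
\partial_tu-\Delta u=1_OF,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0
\]
satisfies $u(T)=0$. Let $\Pi_k$ be the spectral projection of the Dirichlet Laplacian on $\Omega$ onto $[0,k^2]$.

\begin{theorem}\label{th:heat}
Let $d\ge5$ and $p>2$. There exist a bounded Lipschitz domain $\Omega\subset\R^d$ and numbers $k_j\to\infty$ such that the following holds for every measurable $O\Subset\Omega$.
\begin{enumerate}
\item[(a)] For all large $j$, there is a non-zero $v_j$ in the range of $\Pi_{2k_j}$ with
\[
\|v_j\|_{L^2(O)}\le\exp(-k_j^p)\|v_j\|_{L^2(\Omega)}.
\]
\item[(b)] The heat equation is not null controllable from $O$ in any time $T>0$.
\end{enumerate}
\end{theorem}

By \cite{AEWZ}, ``Lipschitz'' cannot be replaced here by ``$C^1$''.

\subsection{Outline of the construction}

The following description is informal and is not used in the proofs. We cut thin grooves into a concave wall. A wave with large angular momentum is held at the bottom of a groove by the centrifugal barrier, and decays in the direction $t$ towards the mouth. We want its rate of decay to grow like a large power of $t$.

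A mode that oscillates across a groove decays faster where the groove narrows. A Lipschitz groove, however, must widen along some fixed direction. We let the groove run round a closed loop with coordinate $y$, and give one wall oblique ridges. The groove then widens along $\partial_t-\partial_y$, but narrows in many places along $\partial_t$.

At such places there are local solutions, called \emph{peaks}, which rise above the incoming wave at their centres and fall below it at their edges. Under each peak we place the source of a new wave, called a \emph{carrier}. It starts slightly above the incoming wave and decays slightly faster. Every piece is cut off only where another piece is exponentially larger. Since the groove is thin, these errors can be removed by a tiny displacement of one wall.

\subsection{Structure of paper}

\emph{Section \ref{sec:prelim}:} The interface formulation is set up, and Theorem \ref{th:main} is reduced to the existence of quasimodes.

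\noindent\emph{Section \ref{sec:main}:} The quasimodes are constructed.

\noindent\emph{Section \ref{sec:heat}:} Theorem \ref{th:heat} is proved.

\noindent\emph{Appendix \ref{app}:} A local observability inequality is proved.

\section{Preliminaries and reformulation of the result}\label{sec:prelim}

Throughout this section, $k_0$ is a large positive number, $k_1=k_0+i$, and exponents denoted by $C$ depend only on $d$.

\subsection{Domain decomposition}

Let $\mathbb B$ be an open ball containing $K$, with boundary $\Gamma$. Extending functions by zero to $K$, put
\[
\cH=H^1(\mathbb B),\qquad \cV=\{u|_{\mathbb B}:u\in H^1_0(K^c)\}\subset\cH.
\]
Let $\cN(k)$ be the outgoing Dirichlet-to-Neumann operator of the exterior of $\mathbb B$, and define on $\cH$ the form
\[
\mathfrak a_k(u,v)=\int_{\mathbb B}\big(\nabla u\cdot\nabla\bar v-k^2u\bar v\big)-\langle\cN(k)u,v\rangle_\Gamma .
\]
If $\tilde u$ extends $u$ by the $L^2$ solution at frequency $k_1$, then $\mathfrak a_{k_1}(u,u)=\|\nabla\tilde u\|^2-k_1^2\|\tilde u\|^2$. Taking real and imaginary parts gives
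\begin{equation}\label{eq:coercive}
|\mathfrak a_{k_1}(u,u)|\ge k_0^{-C}\|u\|_\cH^2 .
\end{equation}
We may therefore define $\cK(k):\cH\to\cV\subset\cH$ by
\[
\mathfrak a_{k_1}(\cK(k)u,v)=(\mathfrak a_k-\mathfrak a_{k_1})(u,v)\qquad\text{for all }v\in\cV,
\]
and put $\cT(k)=I+\cK(k)$. The obstacle enters only through $\cV$.

\begin{lemma}\label{lem:family}
On the disc $|k-k_0|<8$, $\cK$ is analytic with values in the Schatten class $\mathfrak S_{2d}$, with norm at most $k_0^C$. The resonances in this disc are the points where $\ker\cT(k)\ne\{0\}$.
\end{lemma}

\begin{proof}
The exterior of a ball is non-trapping. Hence its outgoing Dirichlet resolvent $R_\Gamma(k)$ is analytic in the disc, and its cut-off norm from $L^2$ to $H^2$ is at most $k_0^C$ \cite[Section 4.6]{DZ}.

Let $u_1$ be the $L^2$ solution at frequency $k_1$ with data $g\in H^{1/2}(\Gamma)$, and let $\zeta$ be a cut-off equal to $1$ near $\Gamma$. The outgoing solution at frequency $k$ is $\zeta u_1+R_\Gamma(k)(\Delta+k^2)(\zeta u_1)$. So $\cN(k)-\cN(k_1)$ has norm at most $k_0^C$ on $H^{1/2}(\Gamma)$, and
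\[
|(\mathfrak a_k-\mathfrak a_{k_1})(u,v)|\le k_0^C\|u\|_\cH\big(\|v\|_{L^2(\mathbb B)}+\|v\|_{L^2(\Gamma)}\big).
\]
The maps $\cH\to L^2(\mathbb B)$ and $\cH\to L^2(\Gamma)$ belong to $\mathfrak S_{2d}$. With \eqref{eq:coercive}, this proves the first assertion.

Finally, $\cT(k)u=0$ means that $u\in\cV$ and $\mathfrak a_k(u,\cdot)=0$ on $\cV$. This says that $u$ extends to an outgoing solution on $K^c$.
\end{proof}

\subsection{Locating and perturbing the zeros}

\begin{lemma}\label{lem:quasi}
There is $C_d$ such that the following holds for $p>C_d$ and large $k_0$. Suppose that $u\in H^1_0(K^c)$ is supported in $\mathbb B$, $\|u\|_{L^2}=1$ and $\|(\Delta+k_0^2)u\|_{L^2(K^c)}\le\exp(-k_0^p)$. Then there is a resonance within distance $\exp(-k_0^{p-C_d})$ of $k_0$.
\end{lemma}

\begin{proof}
Let $\mathsf d(k)=\det_{2d}\cT(k)$ be the regularised determinant, so that $\mathsf d(k_1)=1$. By Lemma \ref{lem:family} and Carleman's inequalities \cite[Section XI.9]{DS},
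\[
|\mathsf d(k)|+\|\mathsf d(k)\cT(k)^{-1}\|\le\exp(k_0^C).
\]
For $v\in\cV$ we have $\mathfrak a_{k_1}(\cT(k_0)u,v)=\mathfrak a_{k_0}(u,v)$. Hence $\|\cT(k_0)u\|_\cH\le k_0^C\exp(-k_0^p)$, and $\log|\mathsf d(k_0)|\le k_0^C-k_0^p$.

By Jensen's formula, $\mathsf d$ has at most $k_0^C$ zeros in $|k-k_1|\le3$. Divide out their Blaschke product and apply Harnack's inequality. If $\rho$ is the distance from $k_0$ to the nearest zero, this gives
\[
\log|\mathsf d(k_0)|\ge-k_0^C\big(1+\log^+(1/\rho)\big).
\]
The lemma follows by comparing the two bounds.
\end{proof}

Closed subspaces $\cV_n\subset\cH$ converge to $\cV$ in the \emph{Mosco sense} if every element of $\cV$ is a norm limit of elements of $\cV_n$, and every weak limit of elements of a subsequence of the $\cV_n$ lies in $\cV$. The next lemma is the stability argument of \cite{RS} in our setting.

\begin{lemma}\label{lem:mosco}
Let $K_n\subset\mathbb B$ be obstacles whose spaces $\cV_n$ converge to $\cV$ in the Mosco sense. Then every resonance of $K$ in $|k-k_0|<8$ is a limit of resonances of $K_n$.
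\end{lemma}

\begin{proof}
Let $S_n,S:\cH^*\to\cH$ be the solution operators of $\mathfrak a_{k_1}$ on $\cV_n$ and $\cV$. For $F\in\cH^*$, the sequence $S_nF$ is bounded by \eqref{eq:coercive}. Mosco convergence identifies each weak limit as $SF$, and \eqref{eq:coercive} then gives norm convergence.

The operator $\cH\to\cH^*$ defined by $\mathfrak a_k-\mathfrak a_{k_1}$ is compact and continuous in $k$. Therefore $\cT_n(k)\to\cT(k)$ in norm, locally uniformly. The Gohberg--Sigal version of Rouch\'e's theorem \cite{GS}, applied on small circles about the resonance, completes the proof.
\end{proof}

\subsection{Reformulation of Theorem \ref{th:main}}

Section \ref{sec:main} is devoted to the following proposition.

\begin{prop}\label{prop:quasi}
Let $d\ge5$ and $p>1$. There exist a bounded Lipschitz domain $\Omega$, a Lipschitz obstacle $K$ with $\Omega\subset K^c$ and $\Omega$ in the convex hull of $K$, numbers $k_j\to\infty$ and functions $u_j\in H^1_0(\Omega)$ such that
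\[
\|u_j\|_{L^2}=1,\qquad\|(\Delta+k_j^2)u_j\|_{L^2(K^c)}\le\exp(-k_j^p).
\]
Every compact subset of $\Omega$ meets only finitely many of the supports of the $u_j$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply the proposition with $p+C_d+1$ in place of $p$, and discard finitely many $j$. Since $u_j$ has compact support, $u_j=-R(k_j)(\Delta+k_j^2)u_j$. This gives the resolvent bound, and Lemma \ref{lem:quasi} gives $\lambda_j$.

By \cite[Theorem 1.12]{Verchota}, $K$ is the intersection of a decreasing sequence of smooth obstacles with uniformly bounded Lipschitz character. The spaces $\cV_n$ increase and their union is dense in $\cV$, so they converge in the Mosco sense. Part (b) follows from Lemma \ref{lem:mosco}.
\end{proof}

\section{Main construction}\label{sec:main}

We work in $\R^5$ and, until Subsection \ref{subsec:proof}, with a single groove. Subsection \ref{subsec:correct} shows that a good approximate solution becomes exact after one wall is moved. Subsections \ref{subsec:levels}--\ref{subsec:approx} construct such an approximate solution.

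From now on $C$, $c$ and the constants in $O(\cdot)$ are absolute. We choose parameters in the following order:
\begin{itemize}
\item absolute constants $M$, $h$ and $\eps$;
\item a large integer $\Lambda$, depending on $p$;
\item $\theta>0$, small in terms of $\Lambda$;
\item a negative power of two $\delta$, small in terms of $\theta$;
\item a negative power of two $T_0$, small in terms of $\delta$.
\end{itemize}
The symbol $o(\cdot)$ refers to $T_0\to0$ with the other parameters fixed.

\subsection{Initial reductions}

Write points of $\R^5$ as $(Y,Z,s)\in\R^2\times\R^2\times\R$. Let $(\rho,\phi)$ and $(r,y)$ be polar coordinates for $Y$ and $Z$, and put
\[
\Omega_0=\{\rho<1,\ r<2,\ 0<s<\pi\},\qquad t=1+\delta-\rho,\qquad x=r-1-2\delta .
\]
Thus the wall $\rho=1$ of $\Omega_0$ is $t=\delta$. Let $m=T_0^{-2}$. For a function $U(t,Z,s)$,
\begin{equation}\label{eq:reduce}
(-\Delta-k^2)\big(\rho^{-1/2}\cos(m\phi)U\big)=\rho^{-1/2}\cos(m\phi)LU,
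\end{equation}
where $L$ acts on $\R^4$ and is given by
\[
L=-\Delta+q(t),\qquad q=V-k^2,\qquad V(t)=\frac{m^2-1/4}{(1+\delta-t)^2}.
\]

Fix $\chi_*\in C_c^\infty((1,2))$ with $0\le\chi_*\le1$, $|\chi_*'|\le5$ and $\chi_*=1$ on $[\frac54,\frac74]$. Put $W=t$ for $t\le T_0$. On each \emph{band} $T\le t\le2T$, with $T=2^jT_0$ and $j\ge0$, put
\[
W(t,y)=t+\frac T{10}\,\chi_*(t/T)\sin\frac{\Lambda(t+y)}T .
\]
Then $W$ is $2\pi$-periodic in $y$, $|W-t|\le t/10$, and $(\partial_t-\partial_y)W\ge\frac12$.

The width $w$ of the groove will be a small modification of $\theta W$. Writing $\varrho=\theta t$, it will satisfy
\begin{equation}\label{eq:wall}
\begin{gathered}
w=\varrho\ \text{ for }t\le T_0,\qquad |w-\varrho|\le\varrho/5,\\
(\partial_t-\partial_y)w\ge\theta/3,\qquad|\partial^aw|\le C_a\varrho^{1-|a|},
\end{gathered}
\end{equation}
with $C_a$ depending only on the multi-index $a$. Define
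\[
\cG=\{T_0/2<t<2\delta,\ 0<x<w(t,y)\}\subset\R^3,\qquad\cD=\cG\times(\R/2\pi\Z).
\]
We round off the two bottom edges of $\cG$ within distance $\varrho/10$. This is done independently of $y$, with uniformly smooth curves at scale $\varrho$, keeping the section $t<T_0$ convex.

For $X=(t,y,s)$ with $T_0/2\le t\le\delta$, the \emph{cell} $Q_j(X)$ consists of the points of $\cD$ whose coordinates $t,y,s$ differ from those of $X$ by less than $j\varrho(X)$. After rescaling by $\varrho$, the cells with $j\le20$ have uniformly smooth walls and thickness comparable to $1$, whatever the parameters.

\subsection{Correcting an approximate solution}\label{subsec:correct}

Fix a smooth function $\eta$ of $x/\varrho$ which equals $1$ near $0$ and vanishes on $[\frac12,\infty)$. For a small function $f(t,y,s)$, let $\Psi_f$ be the map which replaces $x$ by $x+\eta f$. It moves the wall $x=0$ to $x=f$.

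\begin{prop}\label{prop:correct}
There is an absolute constant $M$ with the following property. Let $\omega$ and $N$ be functions of $(t,y)$. Let $U$ be real, $C^3$ up to the boundary, odd in $s$, and zero on $\partial\cD$, for $t\le3\delta/2$. Suppose that for every $X$, with $\omega$, $N$ and $\varrho$ evaluated at $X$:
\begin{enumerate}
\item[(i)] $N\ge|\log\varrho|$, and on $Q_{20}(X)$ the functions $\omega$ and $N$ vary by at most $N$ and $N/M$ respectively;
\item[(ii)] $\varrho^2|q|\le N^2$ on the complex disc of radius $20\varrho$ about $t$;
\item[(iii)] $\|U\|_{L^2(Q_1)}\ge e^{\omega-N}$, $\ \|U\|_{C^3(Q_8)}\le e^{\omega+N}$ and $\ \|LU\|_{C^1(Q_8)}\le e^{\omega-MN}$.
\end{enumerate}
Then there exist $f\in C^1$ and $u\in H^1(\Psi_f(\cD)\cap\{t<\delta\})$ as follows. The function $f$ is even in $s$, vanishes near the rounded edges and satisfies $|f|+|\nabla f|\le e^{-2N}$ for $t\le\delta$. The function $u$ is odd in $s$, vanishes on $\partial\Psi_f(\cD)$, solves $Lu=0$, and satisfies
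\[
\|u\circ\Psi_f-U\|_{H^1(Q_1(X)\cap\{t<\delta\})}\le e^{\omega-2N}\qquad\text{for all }X.
\]
\end{prop}

\begin{proof}
By (i), $N$ is large and fixed powers of $\varrho$ are absorbed in factors $e^{CN}$. Let $a$ be the bilinear form of $L$ on $\cD$, and let $a_f$ be the pull-back of its form on $\Psi_f(\cD)$. The coefficients of $a_f$ are smooth functions of $\eta f$ and $\nabla(\eta f)$. We seek $v\in H^1_0(\cD)$ and $f$ such that $a_f(U+v,\psi)=0$ for all $\psi\in H^1_0(\cD\cap\{t<\delta\})$.

\emph{Linearisation.} Extend $U$ across the wall, and let $J_f$ be the Jacobian of $\Psi_f$. Then $a_f(U\circ\Psi_f,\psi)=\int(LU)\circ\Psi_f\,\psi J_f$. Differentiating at $f=0$ gives
\[
a'(f)(U,\cdot)=Bf+\operatorname{div}(\eta f\,LU\,\partial_x),\qquad\text{where}\quad\langle Bf,\psi\rangle=-a(\eta f\partial_xU,\psi).
\]
Consequently,
\begin{gather*}
a_f(U+v,\cdot)=LU+Lv+Bf+\mathcal E(v,f),\\
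\mathcal E(v,f)=\operatorname{div}(\eta f\,LU\,\partial_x)+(a_f-a)(v,\cdot)+(a_f-a-a'(f))(U,\cdot).
\end{gather*}

\emph{The local linear problem.} Let $\Sigma(X)$ be the box in the wall $x=0$ on which $t-t_X\in(\varrho,2\varrho)$ and $|y-y_X|,|s-s_X|<\varrho$. Let $\|B^*\psi\|$ be the norm of $f\mapsto e^{-\omega}\langle Bf,\psi\rangle$ on $H^4_0(\Sigma(X))$. Lemma \ref{lem:obs} states that, if $M$ is large enough, then for $\psi\in H^1_0(\cD)$ and $0<\nu<1$,
\begin{equation}\label{eq:obs}
\|\psi\|_{H^1(Q_3)}\le\nu\|\psi\|_{H^1(Q_8)}+(e^N/\nu)^C\big(\|L\psi\|_{H^{-1}(Q_8)}+\|B^*\psi\|\big),
\end{equation}
with $C$ independent of $M$. Let $F$ be a functional with $|F(\psi)|\le\|\psi\|_{H^1(Q_3)}$. By \eqref{eq:obs} and the Hahn--Banach theorem, there are $v\in H^1_0(Q_8)$ and $f\in H^4_0(\Sigma(X))$ with
\begin{equation}\label{eq:local}
|(F+Lv+Bf)(\psi)|\le\nu\|\psi\|_{H^1(Q_8)},\qquad\|v\|_{H^1}+e^\omega\|f\|_{H^4}\le C(e^N/\nu)^C .
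\end{equation}
Since the wall has dimension three, the $H^4$ norm controls the $C^1$ norm.

\emph{The global linear problem.} For a constant $M_1$, put
\begin{align*}
\|F\|_*&=\sup_X\,e^{-\omega+MN}\|F\|_{H^{-1}(Q_2\cap\{t<\delta\})},\\
\|(v,f)\|_\sharp&=\sup_X\,e^{(M-M_1)N}\big(e^{-\omega}\|v\|_{H^1(Q_2)}+\|f\|_{C^1(Q_2)}\big).
\end{align*}
Split $F$ by a partition of unity subordinate to a family of cells $Q_2$ with bounded overlap. Extend each piece by the Hahn--Banach theorem, and apply \eqref{eq:local} with $\nu=e^{-C_2N}$. By (i), the weights of overlapping cells differ by factors $e^{O(N)}$, with an implied constant independent of $M$. So for absolute constants $C_2$ and $M_1$, the sum of the local solutions satisfies
\begin{equation}\label{eq:global}
\|F+Lv+Bf\|_*\le\tfrac14\|F\|_*,\qquad\|(v,f)\|_\sharp\le\|F\|_* .
\end{equation}
If $F$ is odd in $s$, we may replace $v$ by its odd part and $f$ by its even part.

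\emph{Iteration.} Each term of $\mathcal E$ contains two small factors. By (ii) and (iii), on the ball $\|(v,f)\|_\sharp\le2$ the map $\mathcal E$ is Lipschitz into $\|\cdot\|_*$ with constant at most $\sup_Xe^{(2M_1+C-M)N}$. This is less than $\frac14$ if $M$ is large enough.

Start from $(v,f)=0$, where the residual is $LU$ and $\|LU\|_*\le1$. At each step, add the solution of \eqref{eq:global} with $F$ equal to the current residual. The norm of the residual is at least halved, so the iterates stay in the ball and converge to a solution. Put $u=(U+v)\circ\Psi_f^{-1}$.
\end{proof}

\subsection{Levels and frequencies}\label{subsec:levels}

Put $\tau_0^2=2m^2T_0=2T_0^{-3}$. For complex $|t|\le3\delta$,
\begin{equation}\label{eq:Vprime}
q'(t)=V'(t)=(1+O(\delta))\,\tau_0^2/T_0 .
\end{equation}
The set $\cG_*=\cG\cap\{t<T_0\}$ is invariant under rotation in $y$ and does not depend on the choice of $w$. Let $\lambda$ be the first Dirichlet eigenvalue of $-\Delta+V$ on $\cG_*$. Let $g_*>0$ be the eigenfunction with maximum $1$; it is independent of $y$. Testing on a ball of radius $T_0(\tau_0T_0)^{-2/3}$ touching the bottom gives $\lambda=V(T_0/2)+o(\tau_0^2)$. We set
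\[
n_0=\lceil\tau_0\rceil,\qquad k^2=\lambda+n_0^2 .
\]
Then $k$ is comparable to $T_0^{-2}$ and, for $T_0/2\le t\le2\delta$,
\begin{equation}\label{eq:q}
q(t)=\tau_0^2\big[(1+O(\delta))(t/T_0-\tfrac12)-1+o(1)\big].
\end{equation}

The constants $h$ and $\eps$ are fixed in Subsections \ref{subsec:peaks} and \ref{subsec:approx}. Put
\[
D=\lceil1/\eps\rceil+4,\qquad\alpha=\frac h{2(D+1)},\qquad I=\Big\lfloor\frac\Lambda{4D}\Big\rfloor-1,
\]
and take $\Lambda$ so large that
\begin{equation}\label{eq:Lambda}
\Lambda\ge D^2/\eps,\qquad(1+\alpha)^I\ge2^{2p+2}.
\end{equation}
In each band with $T_0\le T\le\delta/4$, put $\ell=T/\Lambda$ and mark the \emph{levels} $t=\frac54T+2D\ell j$, $1\le j\le I$. List all levels as $t_1<\dots<t_{i_*}$, and let $\ell_i$ be the value of $\ell$ at $t_i$.

The \emph{centres} of level $i$ are the points $P=(t_i,y_P)$ with $(t_i+y_P)/\ell_i\in\pi+2\pi\Z$. They form a set $\mathcal P_i$ with spacing $2\pi\ell_i$. Near a centre we use the coordinates
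\[
\xi=(\xi_1,\xi_2)=(t-t_i,\,y-y_P)/\ell_i .
\]

For $i\ge1$, define inductively
\[
\tau_i^2=q(t_i)+n_{i-1}^2,\qquad n_i=\Big\lceil\big((1+\alpha)^2\tau_i^2-q(t_i)\big)^{1/2}\Big\rceil,\qquad\sigma_i=\tau_i\ell_i,
\]
and put $\sigma_0=\tau_0T_0/\Lambda$. Since $q$ increases, $\tau_{i+1}\ge(1+\alpha)\tau_i$ for $i\ge1$. From \eqref{eq:Vprime}--\eqref{eq:Lambda} we get, for a level in the band $T$,
\begin{equation}\label{eq:tau}
\tau_i^2\ge0.7\,\tau_0^2(T/T_0)^{4p+4},\qquad|q(t_i)|\le0.4\,\tau_i^2,\qquad|q'|\le C\tau_i^2/T .
\end{equation}
It follows that consecutive $\tau_i$, and consecutive $\sigma_i$, are comparable. It also follows that $n_{i-1}\ge c\tau_i$ and $n_i-n_{i-1}\ge c\alpha\tau_i$.

All of $k$, $\tau_i$ and $1/\varrho$ are bounded by fixed powers of $1/T_0$, whereas $\sigma_i\ge cT_0^{-1/2}/\Lambda$. Hence any fixed power of these quantities is $e^{o(\sigma_i)}$. We call such factors \emph{polynomial}.

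\subsection{Peaks}\label{subsec:peaks}

The next lemma is the step that uses the narrowing of the groove along $\partial_t$.

\begin{lemma}\label{lem:peak}
There are absolute constants $r_1,c_1\in(0,\frac1{10})$ as follows. For each centre $P$ of level $i$, in the band $T$, there are real smooth functions $S_P(\xi)$, $e_P(\xi)$ and $A_P(\xi,x)$, defined for $|\xi|\le2r_1$ and $0\le x\le3\theta T$, with these properties.
\begin{enumerate}
\item[(a)] $S_P(0)=0$, $|\nabla_\xi S_P|\le2$ and $S_P(\xi)\ge\xi_1+c_1|\xi|^2$.
\item[(b)] $A_P$ vanishes on $x=0$ and on $x=\theta W(1+e_P)$, and $\|e_P\|_{C^a}\le C_a\theta\Lambda+o(1)$ for each $a$.
\item[(c)] $A_P$ and its derivatives up to order three are at most $e^{-\sigma_iS_P+\eps\sigma_i}$. The $L^2$ norm of $A_P$ over the section of a cell $Q_1$ lying in $|\xi|\le2r_1$ is at least $e^{-\sigma_iS_P-\eps\sigma_i}$.
\item[(d)] $(-\Delta+q+1)A_P$ and its gradient are at most $e^{-\sigma_iS_P-c_1\sigma_i}$.
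\end{enumerate}
\end{lemma}

\begin{proof}
Drop the indices and use the variables $\xi$ and $z=x/\ell$. The coefficients of $\Delta$ in these variables are holomorphic in the unit polydisc, and within $O(\delta)$ of the Euclidean ones. The equation to be solved is $(\Delta-\sigma^2b)A=0$, where $b=(q+1)/\tau^2$. By \eqref{eq:tau}, $|b(0)|\le\frac12$ and $b'=O(1/\Lambda)$. Put
\[
\hat w(\xi)=\frac WT=\frac{t_i}T+\frac{\xi_1}\Lambda-\frac1{10}\sin(\xi_1+\xi_2),\qquad\mu(\xi)=\sqrt{1-b(0)}\;\frac{\hat w(0)}{\hat w(\xi)} .
\]
These data range over a compact family of holomorphic functions, so the neighbourhoods and constants below are absolute.

By the Cauchy--Kovalevskaya theorem, solve on $z=0$ the problem
\[
\nabla S\cdot\nabla S=b+\mu^2,\qquad S(0,\xi_2)=\xi_2^2/2,\qquad\partial_1S(0)=1 .
\]
Differentiating the equation at $0$ gives
\[
\operatorname{Hess}S(0)=\begin{pmatrix}\nu&\nu\\ \nu&1\end{pmatrix}+O(1/\Lambda),\qquad\nu=\frac{1-b(0)}{10\,\hat w(0)}\in\Big[\frac1{35},\frac3{25}\Big].
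\]
This matrix is uniformly positive definite, which proves (a).

Next, solve $\nabla\Phi\cdot\nabla\Phi=b$, with $\Phi=-S$ and $\partial_z\Phi=i\mu$ on $z=0$. The problem is non-characteristic because $\mu\ne0$. We now use the analytic WKB construction \cite[Section 9]{Sj}. Solve
\[
2\nabla\Phi\cdot\nabla a_j+(\Delta\Phi)a_j=-\Delta a_{j-1},\qquad a_{-1}=0,
\]
with $a_0=1$ and $a_j=0$ for $j\ge1$ on $z=0$.

Rectify the vector field $2\nabla\Phi\cdot\nabla$ and divide by $a_0$. Each step then consists of a fixed second order operator followed by integration from $z=0$. In the rectified coordinates, let $\mathsf r=r_2-|z|-\max(|\xi_1|,|\xi_2|)$, with $r_2$ small. By Cauchy's inequalities, one step turns a bound $\mathsf r^{-j}$ into the bound $C(j+1)\mathsf r^{-j-1}$. Hence $|a_j|\le C^{j+1}j!$ on a fixed complex neighbourhood of $0$.

Put $a=\sum_{j\le c\sigma}\sigma^{-j}a_j$, with $c$ small. Then $a=1+O(z)$ and
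\[
(\Delta-\sigma^2b)(ae^{\sigma\Phi})=O(e^{-c'\sigma})e^{\sigma\Phi}
\]
for an absolute $c'>0$. Set $A=\im(ae^{\sigma\Phi})$, which vanishes on $z=0$. For $0\le z\le3\theta\Lambda$,
\[
\re\Phi=-S+O(z^2),\qquad\im\Phi+\sigma^{-1}\arg a=z\big(\mu+O(z)+O(1/\sigma)\big).
\]
Since $\theta\Lambda$ is small and $\theta\Lambda\sigma\to\infty$, this gives (c) and (d).

Finally, $\mu\hat w$ is constant. Let $j$ be the integer nearest to $\theta\Lambda\sigma\mu\hat w/\pi$. By the implicit function theorem, the surface $\sigma\im\Phi+\arg a=\pi j$ is a graph $z=\theta\Lambda\hat w(1+e_P)$, with $e_P=O(\theta\Lambda+1/(\theta\Lambda\sigma))$ in each $C^a$ norm. This proves (b).
\end{proof}

We now fix
\[
h=c_1r_1^2/32,\qquad w=\theta W\Big(1+\sum_P\zeta(\xi)\,e_P(\xi)\Big),
\]
where $\zeta=1$ on $|\xi|\le r_1$ and $\zeta$ is supported in $|\xi|<2r_1$. The terms of the sum have disjoint supports. They change $\nabla w$ by at most $C\theta\Lambda(\theta\Lambda+o(1))$. So \eqref{eq:wall} holds once $\theta\Lambda^2$ is small. Moreover, $A_P$ vanishes on both walls of $\cG$ for $|\xi|\le r_1$.

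\subsection{Carriers}

For $0\le i\le i_*$, put $\kappa_i(t)=(q(t)+n_i^2)_+^{1/2}$. We construct positive functions $g_i$ which solve $(-\Delta+q+n_i^2)g_i=0$ apart from localised errors, together with profiles $\gamma_i$ describing $\log g_i$.

For $i=0$, the potential is $q+n_0^2=V-\lambda$. Put $\gamma_0(t)=-\int_{T_0/2}^t\kappa_0$. Let $g^+$ solve $(-\Delta+V-\lambda)g^+=0$ in $\cG\cap\{t>\frac34T_0\}$, where the potential is positive. Its boundary data are $g_*$ on $t=\frac34T_0$ and zero elsewhere. Let $g_0$ equal $g_*$ for $t\le0.8T_0$ and $g^+$ for $t\ge0.85T_0$, interpolating with a smooth cut-off in between.

For $i\ge1$, define the numbers
\[
E_1=\gamma_0(t_1),\qquad E_{i+1}=E_i+2h\sigma_i-\int_{t_i}^{t_{i+1}}\kappa_i .
\]
These are negative, since each integral is at least $2D\sigma_i$. Let $d_i(t,y)$ be the distance to $\mathcal P_i$ in the metric $\kappa_i(t)^2(dt^2+dy^2)$ on $t\ge t_i-3\ell_i$. Put
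\[
\gamma_i=E_i+2h\sigma_i-d_i .
\]
Let $g_i$ solve the Dirichlet problem in $\cG\cap\{t>t_i-3\ell_i\}$ for
\[
(-\Delta+\kappa_i^2)g_i=\tau_i^2e^{E_i+2h\sigma_i}\sum_{P\in\mathcal P_i}\varphi\big(\tau_i(\,\cdot-\tilde P)\big).
\]
Here $\varphi\ge0$ is a fixed bump function equal to $1$ on the unit ball, and $\tilde P$ is the point above $P$ on the \emph{central surface} $x=\varrho/2$.

Choose cut-offs $\chi_i(t)$ which equal $1$ on $[t_i-\ell_i,\,t_{i+1}+D\ell_{i+1}]$ and have support $[t_i-2\ell_i,\,t_{i+1}+(D+1)\ell_{i+1}]$. We do not cut off $\chi_0$ from below or $\chi_{i_*}$ from above. At most two of the $\chi_i$ are non-zero at any $t$.

By \eqref{eq:tau}, for $-3\ell_i\le t-t_i\le(D+1)\ell_i$ we have
\[
\kappa_{i-1}=\tau_i(1+O(D/\Lambda)),\qquad\kappa_i=(1+\alpha)\tau_i(1+O(D/\Lambda)).
\]
A point at height $t-t_i\ge(D-1)\ell_i$ can be reached from the nearest centre by a segment to height $(D-1)\ell_i$, followed by a segment parallel to the $t$-axis. The sideways displacement is at most $\pi\ell_i$ and costs $O(\sigma_i/D)$. So $d_i=\int_{t_i}^t\kappa_i+O(\eps\sigma_i)$ at such points. Using \eqref{eq:Lambda}, we obtain for $-2\le\xi_1\le D+1$
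\begin{equation}\label{eq:profiles}
\begin{aligned}
\gamma_{i-1}&=E_i-\sigma_i\xi_1+O(\eps\sigma_i),\\
\gamma_i&=E_i+2h\sigma_i-(1+\alpha)\tau_i\dist((t,y),\mathcal P_i)+O(\eps\sigma_i).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:carrier}
The following holds on $\operatorname{supp}\chi_i\cap\{t\le3\delta/2\}$.
\begin{enumerate}
\item[(a)] $g_i$ and its derivatives up to order three are at most $e^{\gamma_i+O(\eps\sigma_i)}$.
\item[(b)] $g_i\ge e^{\gamma_i-O(\eps\sigma_i)}$ within distance $1/\tau_i$ of each point of the central surface with $t\ge T_0/2+\varrho/2$.
\item[(c)] $(-\Delta+V-\lambda)g_0$ and its gradient are at most $e^{\gamma_0-c\Lambda\sigma_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bounds in $L^2$ give pointwise bounds on derivatives, at polynomial cost, by elliptic estimates on balls of radius $1/\tau_i$. On the set in question, $\kappa_i\le C\tau_i$ and $d_i\le C\Lambda\sigma_i$.

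For $i\ge1$ we have $|\nabla d_i|\le\kappa_i$ in $\R^3$, since $r\ge1$. Multiply the equation by $e^{2(1-\eps/\Lambda)d_i}g_i$ and integrate by parts, as in \cite{Agmon}. This bounds $\|e^{(1-\eps/\Lambda)d_i}g_i\|_{L^2}$ by a polynomial multiple of $e^{E_i+2h\sigma_i}$, and (a) follows.

For $i=0$, the function $e^{\gamma_0}$ is a supersolution where $V>\lambda$, because $\kappa_0$ increases. The maximum principle gives $g_*,g^+\le e^{\gamma_0}$. On $\frac34T_0<t<T_0$ it also gives $0\le g^+-g_*\le e^{\gamma_0(T_0)}$. Since $\gamma_0(T_0)\le\gamma_0(0.9T_0)-c\Lambda\sigma_0$, this proves (a) and (c).

For (b), let $X$ and $X'$ be points of the central surface with $|X-X'|\le\varrho/8$. The ball of radius $\varrho/4$ about $X$ lies in $\cG$. Let $\bar\kappa$ be the maximum of $\kappa_i+1/\varrho$ on this ball. Suppose that a non-negative supersolution is at least $1$ within distance $1/\tau_i$ of $X$. Compare it with the radial solution
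\[
\frac{\sinh\big(\bar\kappa(\varrho/4-|\cdot-X|)\big)}{|\cdot-X|}.
\]
This shows that it is at least $(C\tau_i\varrho)^{-1}e^{-\bar\kappa|X-X'|}$ within distance $1/\tau_i$ of $X'$.

Iterate along the paths used for \eqref{eq:profiles}, lifted to the central surface. There are $O(1/\theta)$ steps, and $\kappa_i$ varies by $O(\sqrt\theta\,\tau_i)$ on each ball. So the total exponent differs from the length of the path in the metric above by $O(\sqrt\theta+\delta)\Lambda\sigma_i+o(\sigma_i)\le\eps\sigma_i$.

It remains to start the iteration. For $i\ge1$, comparison on a ball of radius $C/\tau_i$ gives $g_i\ge ce^{E_i+2h\sigma_i}$ within distance $1/\tau_i$ of each $\tilde P$. For $i=0$, the maximum of $g_*$ is attained where $V\le\lambda$, hence within $o(T_0)$ of the bottom. By the gradient estimate, it is at distance at least $c/\tau_0$ from the boundary. Harnack's inequality on a chain of $O(\tau_0\varrho)$ balls of radius $c/\tau_0$ takes us to the central surface, with a loss $e^{O(\theta\Lambda\sigma_0)}$. As $g_*$ is independent of $y$, we may start at any $y$. We then iterate with $g_*$ and afterwards with $g^+\ge g_*$.
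\end{proof}

\subsection{The approximate solution}\label{subsec:approx}

Let $\zeta_1(\xi)$ equal $1$ for $|\xi|\le r_1/2$ and vanish for $|\xi|\ge r_1$. Define
\[
U=\sum_{i=0}^{i_*}\chi_i\,g_i\sin(n_is)+\sum_{i=1}^{i_*}\sum_{P\in\mathcal P_i}e^{E_i+4h\sigma_i}\,\zeta_1(\xi)A_P\sin s .
\]
This function is real, odd in $s$, and zero on $\partial\cD$. The profile of the peak at $P$ is
\[
\pi_P=E_i+4h\sigma_i-\sigma_iS_P(\xi),\qquad|\xi|\le r_1 .
\]
Let $\omega(t,y)$ be the maximum of the profiles present at $(t,y)$, where $\gamma_i$ is present on $\operatorname{supp}\chi_i$. Let $\sigma(t)$ be the function with $\sigma(t_i)=\sigma_i$ whose logarithm is affine between levels and constant outside $[t_1,t_{i_*}]$.

\begin{lemma}\label{lem:approx}
For suitable absolute constants $C_1$ and $\eps$, the hypotheses of Proposition \ref{prop:correct} hold with $N=C_1\eps\,\sigma(t)$, and $N\le\sigma(t)/10$.
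\end{lemma}

\begin{proof}
Take $\eps$ small compared with $h$. By \eqref{eq:profiles}, Lemma \ref{lem:peak}(a) and the definitions of $\alpha$ and $h$, the following inequalities hold near level $i$:
\begin{equation}\label{eq:dominate}
\begin{aligned}
\gamma_i&\le\gamma_{i-1}-h\sigma_i&&\text{for }-2\le\xi_1\le-1,\\
\gamma_{i-1}&\le\gamma_i-h\sigma_i&&\text{for }D\le\xi_1\le D+1,\\
\pi_P&\le\gamma_{i-1}-h\sigma_i&&\text{for }r_1/2\le|\xi|\le r_1,\\
\gamma_i&\le\pi_P-h\sigma_i&&\text{on the source at }\tilde P.
\end{aligned}
\end{equation}
For the second line, note that $\gamma_i-\gamma_{i-1}\ge(2h-\alpha(D+1)-O(\eps))\sigma_i$ there. For the third, note that $c_1|\xi|^2\ge8h$.

Thus no profile is maximal near the place where it is cut off. In particular, $\omega$ is continuous, with Lipschitz constant $O(\tau_i)$ on $\operatorname{supp}\chi_i$. On that set $\sigma(t)$ is comparable to $\sigma_i$, $|q|\le C\tau_i^2$, and $\tau_i\varrho=O(\theta\Lambda\sigma_i)$. Also, $\log\sigma$ varies by $O(\theta\Lambda)$ on a cell. Hypotheses (i) and (ii) follow when $\theta$ is small.

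The upper bound on $U$ in (iii) follows from Lemmas \ref{lem:peak}(c) and \ref{lem:carrier}(a), if $C_1$ is large enough.

For the lower bound, at most three terms of $U$ are present in a cell. Their frequencies in $s$ are among $1$, $n_{i-1}$ and $n_i$, and these differ by at least $c\alpha\tau_i$. Since $\alpha\tau_i\varrho\to\infty$, the corresponding sines, normalised on an interval of length $2\varrho$, have inner products $o(1)$. Before normalisation, their squared norms are at least $c\varrho^3$. So $\|U\|_{L^2(Q_1)}$ is bounded below by the norm of each coefficient, up to a polynomial factor. Take the term with the maximal profile. Its cut-off equals $1$ on the cell by \eqref{eq:dominate}, so Lemma \ref{lem:peak}(c) or \ref{lem:carrier}(b) gives the required bound.

Finally, $LU$ consists of commutators with the cut-offs, the sources of the carriers, and the errors in Lemmas \ref{lem:peak}(d) and \ref{lem:carrier}(c). By \eqref{eq:dominate} and those lemmas, all of these and their gradients are bounded by
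\[
\exp\big(\omega-ch\sigma(t)+O(\eps\sigma(t))\big).
\]
Since $M$, $h$ and $C_1$ do not depend on $\eps$, this is at most $e^{\omega-MN}$ when $\eps$ is small enough.
\end{proof}

\subsection{Proof of Proposition \ref{prop:quasi}}\label{subsec:proof}

\emph{One groove.} Let $f$ and $u$ be given by Proposition \ref{prop:correct} and Lemma \ref{lem:approx}. Being odd and $2\pi$-periodic in $s$, the function $u$ vanishes on $s=0$ and $s=\pi$. Define the groove
\[
G_\delta=\{(Y,Z,s):(t,Z,s)\in\Psi_f(\cD),\ t\le\delta,\ 0<s<\pi\}.
\]
Let $\zeta_2(t)$ equal $1$ for $t\le\delta/2$ and vanish for $t\ge3\delta/4$.

At the bottom of the groove $\omega=0$, so $\|\zeta_2u\|_{L^2}\ge e^{-\sigma_1}$. The last level satisfies $t_{i_*}\le7\delta/16$, and $\ell_{i_*}=\delta/(4\Lambda)$. Hence, for $\delta/2\le t\le\delta$,
\[
\omega=\gamma_{i_*}\le(2h-\Lambda/4)\sigma_{i_*}.
\]
Summing over polynomially many cells gives $\|L(\zeta_2u)\|_{L^2}\le e^{-3\sigma_{i_*}}$. By \eqref{eq:tau}, $\sigma_{i_*}\ge T_0^{-2p-2}\ge k^p$ when $T_0$ is small in terms of $\delta$. Since $\sigma_1\le\sigma_{i_*}$, we obtain
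\begin{equation}\label{eq:final}
\|L(\zeta_2u)\|_{L^2}\le\exp(-2k^p)\,\|\zeta_2u\|_{L^2}.
\end{equation}
By \eqref{eq:reduce}, the function $\rho^{-1/2}\cos(m\phi)\zeta_2u$ satisfies the same inequality in $G_\delta$, with $\Delta+k^2$ in place of $L$. It satisfies the Dirichlet condition and vanishes near the mouth $t=\delta$.

\emph{The domain.} Keep $\Lambda$ and $\theta$ fixed, and take $\delta_j=4^{-j}\delta_0$ with $\delta_0$ small. Perform the construction for each $\delta_j$, and put
\[
\Omega=\Omega_0\cup\bigcup_jG_{\delta_j}.
\]
The grooves are disjoint, since $G_{\delta_j}$ lies in $1+\delta_j<r<1+3\delta_j$. They lie in $\rho\ge1$, within distance $\delta_j$ of the wall. After normalisation, the functions above are the required $u_j$, and $k_j\to\infty$.

To see that $\Omega$ is Lipschitz, consider the vector
\[
\mathbf e=-\partial_\rho-\partial_y+\tfrac\theta6\,\partial_r,
\]
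which is constant in the coordinates $(\rho,\phi,r,y,s)$. In every groove, \eqref{eq:wall} and the bound on $\nabla f$ give
\[
\mathbf e\,t=1,\qquad\mathbf e\,(x-f)\ge\theta/12,\qquad\mathbf e\,(w-x)\ge\theta/6 .
\]
The gradients of these three functions are bounded uniformly in $j$, and the normals on the rounded edges are positive combinations of the adjacent ones.

So there is an open cone about $\mathbf e$, independent of $j$, such that a point of a groove moving in a direction of the cone remains in the groove until it enters $\Omega_0$. Near $s=0$ or $s=\pi$, we use the half of the cone which points into $0<s<\pi$. Thus, near each boundary point in the closure of the grooves, $\Omega$ is invariant under small translations in a fixed open cone. This implies that it is locally the region above a Lipschitz graph, a property preserved by smooth changes of coordinates. Elsewhere $\Omega$ coincides with the convex set $\Omega_0$.

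For $d>5$, replace $\Omega$ by $\Omega\times(0,\pi)^{d-5}$ and multiply $u_j$ by the product of the sines of the new variables. This adds $d-5$ to $k_j^2$, which the factor $2$ in \eqref{eq:final} absorbs.

\emph{The obstacle.} Put
\[
K=[-9,9]^d\setminus\Big(\Omega\cup\big(\{|(Y,Z)|<\tfrac12,\ s>1\}\times(1,2)^{d-5}\big)\Big).
\]
The removed tube joins $\Omega_0$ to the exterior of the cube. It meets two flat faces orthogonally, away from the grooves. So $K$ is a Lipschitz obstacle, and the estimate for $u_j$ holds on $K^c$. \qed

\begin{remark}
Five dimensions are used as follows. The groove has depth $t$ and thickness $x$. The angle $\phi$ provides the trapping, the loop $y$ carries the ridges, and $s$ lets the carriers decay at any prescribed large rate, whatever the shape of $\cG$.
\end{remark}

\section{Proof of Theorem \ref{th:heat}}\label{sec:heat}

Take $\Omega$, $k_j$ and $u_j$ from Proposition \ref{prop:quasi}. Write $r_j=(\Delta+k_j^2)u_j$, so that $\|r_j\|\le\exp(-k_j^p)$. For large $j$, $u_j$ vanishes on $O$.

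By the spectral theorem, $\|(I-\Pi_{2k_j})u_j\|\le\|r_j\|/(3k_j^2)$. Hence $v_j=\Pi_{2k_j}u_j$ satisfies (a).

By duality, null controllability from $O$ in time $T$ implies that there is a constant $C_T$ with
\begin{equation}\label{eq:heatobs}
\|e^{T\Delta}u\|_{L^2(\Omega)}^2\le C_T\int_0^T\|e^{t\Delta}u\|_{L^2(O)}^2\,dt\qquad\text{for all }u\in L^2(\Omega).
\end{equation}
Duhamel's formula gives $\|e^{t\Delta}u_j-e^{-k_j^2t}u_j\|\le t\|r_j\|$. For $u=u_j$ and large $j$, the left-hand side of \eqref{eq:heatobs} is therefore at least $\frac14\exp(-2Tk_j^2)$. The right-hand side is at most $C_TT^3\exp(-2k_j^p)$. Since $p>2$, this is a contradiction as $j\to\infty$, which proves (b). \qed

\appendix
\section{A local observability inequality}\label{app}

We use three known results.

\begin{enumerate}
\item[(F1)] \emph{Propagation of smallness} \cite{LR}. Let $v$ solve a second order elliptic equation with smooth real coefficients in a connected piece $Q'$ of a smooth domain, and vanish on the part of the boundary belonging to that piece. Let $Q\subset Q'$ stay away from the rest of $\partial Q'$, and let $\Sigma'$ be an open subset of that part of the boundary. Then
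\[
\|v\|_{H^1(Q)}\le C\|\partial_\nu v\|_{L^2(\Sigma')}^\beta\|v\|_{H^1(Q')}^{1-\beta}
\]
for some $\beta\in(0,1)$. The constants are uniform under uniform bounds on the geometry, the coefficients and the ellipticity.
\item[(F2)] \emph{Boundary analyticity} \cite{MN}. Where the coefficients and the boundary are analytic, such a solution satisfies $|\partial^av|\le C^{|a|+1}|a|!\,\|v\|_{H^1(Q')}$ up to the boundary.
\item[(F3)] \emph{Measurable sets} \cite{Vessella}; see also \cite{AEWZ}. Suppose that $|\partial^aG|\le AC^{|a|}|a|!$ on a ball, and that $\Sigma'$ is the concentric ball of half the radius. If $E\subset\Sigma'$ has at least half the measure of $\Sigma'$, then $\sup_{\Sigma'}|G|\le C'\|G\|_{L^1(E)}^\beta A^{1-\beta}$, with $C'$ and $\beta\in(0,1)$ independent of $G$ and $E$.
\end{enumerate}

\begin{lemma}\label{lem:obs}
Under the hypotheses of Proposition \ref{prop:correct}, with $M$ larger than an absolute constant, inequality \eqref{eq:obs} holds with an absolute $C$.
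\end{lemma}

\begin{proof}
Rescale by $\varrho(X)$, which changes all norms by factors $e^{O(N)}$. Divide $U$ by $e^{\omega(X)}$. Now $|q|\le N^2$ on a fixed complex neighbourhood. Let $\Sigma'$ be a small ball at the centre of $\Sigma(X)$. Below, $\beta\in(0,1)$ is absolute and may change from line to line.

\emph{Step 1: removing the right-hand side.} Shorten $Q_8$ in the variable $s$ to half-length $a\in[7,8]$. The Dirichlet eigenvalues of $L$ on this product domain have the form $\mu_l+(\pi j/2a)^2$ with $j\ge1$. Each has derivative at most $-c$ in $a$. At most $CN^4$ of them are ever below $1$. So for some $a$, none lies in $(-cN^{-4},cN^{-4})$.

Solving this Dirichlet problem, we can write any $\psi\in H^1(Q_8)$ vanishing on $\partial\cD$ as $\psi=\psi_0+\psi_1$. Both terms vanish on $\partial\cD$, and
\begin{equation}\label{eq:split}
L\psi_0=0\ \text{ in }Q_7,\qquad\|\psi_1\|_{H^1}\le N^C\|L\psi\|_{H^{-1}(Q_8)} .
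\end{equation}

\emph{Step 2: exact solutions.} With two new variables, the function $\psi_0e^{iNs_1+Ns_2}$ is annihilated by
\[
\Delta+(2+q/N^2)\,\partial_{s_1}^2+2\,\partial_{s_2}^2 .
\]
This operator is uniformly elliptic, with uniformly analytic coefficients. The wall $x=0$ is uniformly analytic. Combining (F1), (F2) and (F3) gives
\begin{equation}\label{eq:three}
\|\psi_0\|_{H^1(Q_3)}\le e^{CN}\|\partial_x\psi_0\|_{L^1(E)}^\beta\|\psi_0\|_{H^1(Q_7)}^{1-\beta}
\end{equation}
for every measurable $E\subset\Sigma'$ with $|E|\ge|\Sigma'|/2$.

\emph{Step 3: the normal derivative of $U$.} Split $U=U_0+U_1$ as in \eqref{eq:split}. By (iii) and boundary regularity, $\|U_1\|_{H^1}$ and $\|\partial_xU_1\|_{L^1(\Sigma')}$ are at most $e^{(C-M)N}$. Apply \eqref{eq:three} to $U_0$, taking for $E$ the set where $|\partial_xU|$ is at most its median on $\Sigma'$. If $M$ is large, the two bounds on $U$ in (iii) show that the median is at least $e^{-CN}$. Hence there is $E\subset\Sigma'$ with
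\begin{equation}\label{eq:median}
|E|\ge|\Sigma'|/2,\qquad|\partial_xU|\ge e^{-CN}\ \text{ on }E .
\end{equation}

\emph{Step 4: conclusion.} Let $\psi\in H^1_0(\cD)$, and put
\[
\mathsf o=\|L\psi\|_{H^{-1}(Q_8)}+\|B^*\psi\|,\qquad\mathsf n=\|\psi\|_{H^1(Q_8)} .
\]
Note that $\mathsf o\le e^{CN}\mathsf n$. Green's formula gives
\[
\langle Bf,\psi_0\rangle=\int_{\Sigma(X)}f\,\partial_xU\,\partial_x\psi_0 .
\]
Let $G=\zeta\,\partial_xU\,\partial_x\psi_0$, where $\zeta\in C_c^\infty(\Sigma(X))$ equals $1$ on $\Sigma'$. By \eqref{eq:split}, $\|G\|_{H^{-4}}\le e^{CN}\mathsf o$. By (iii) and (F2), $\|G\|_{H^1}\le e^{CN}\mathsf n$. Interpolation and \eqref{eq:median} give
\[
\|\partial_x\psi_0\|_{L^1(E)}\le e^{CN}\|G\|_{L^2}\le e^{CN}\mathsf o^{1/5}\mathsf n^{4/5}.
\]
Inserting this into \eqref{eq:three} and adding $\psi_1$, we obtain $\|\psi\|_{H^1(Q_3)}\le e^{CN}\mathsf o^\beta\mathsf n^{1-\beta}$. Young's inequality gives \eqref{eq:obs}.
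\end{proof}

\end{document}
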